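\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Leb}{\mathcal{L}^d}
\newcommand{\Ebf}{\mathbf{E}}
\newcommand{\Mbf}{\mathbf{M}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ws}{\overset{*}{\rightharpoonup}}
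\newcommand{\dpr}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Lower semicontinuity without constant rank]{Lower semicontinuity and Young measures without the constant rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak* lower semicontinuity for functionals
\[
 \F(\mu)=\int_\Omega f\Bigl(x,\frac{\mathrm d\mu}{\mathrm d\Leb}\Bigr)\dd x
 +\int_{\overline\Omega}f^\infty\Bigl(x,\frac{\mathrm d\mu^s}{\mathrm d|\mu^s|}\Bigr)\dd|\mu^s|
\]
along sequences of vector measures for which $\A\mu_j$ converges in $W^{-k,1}_{\rm loc}$. Here $f$ is a signed Carath\'eodory integrand of linear growth with a continuous recession function, and $\A$ is any homogeneous constant-coefficient operator of order $k$ with spanning wave cone. No assumption is made on the rank of the symbol. The convexity hypothesis involves only smooth exact solutions of $\A w=0$, and it is necessary for autonomous integrands. It reduces to periodic $\A$-quasiconvexity for a class of operators that strictly contains those of constant rank. Special cases are the lower semicontinuity theorem in $\BV$ and the endpoint $p=1$ of the theorem of M\"uller and Lee--M\"uller--M\"uller on separately convex integrands. The proof establishes Jensen-type inequalities for generalized Young measures by means of martingales.
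\end{abstract}

\maketitle

\section{Introduction}

This paper extends the lower semicontinuity theorem for quasiconvex functionals on $\BV$, in the form given by Rindler \cite[Theorem 1.1]{R12}, from the constraint $\curl\mu=0$ to differential constraints whose symbol may change rank. Let
\[
 \A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,\qquad
 \Ab(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha,\qquad
 \Lambda=\bigcup_{|\xi|=1}\ker\Ab(\xi)
\]
be a constant-coefficient operator of order $k\ge1$ acting on maps $\R^d\to\R^N$, its symbol and its wave cone. Unless stated otherwise we assume
\begin{equation}\label{span}
 \operatorname{span}\Lambda=\R^N .
\end{equation}
Convergence of $\A\mu_j$ in $W^{-k,1}_{\rm loc}(\Omega)$ means that
\begin{equation}\label{constraint}
 \A\mu_j=\sum_{|\alpha|\le k}\partial^\alpha g_{j,\alpha}\quad\text{in }\Omega,
 \qquad g_{j,\alpha}\to g_\alpha\quad\text{in }L^1_{\rm loc}(\Omega).
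\end{equation}
Let $Q=(-1/2,1/2)^d$. A \textbf{test sequence} is an $L^1$-bounded sequence of smooth solutions of $\A w_j=0$ in $Q$ that tends to zero in distributions and satisfies $\lim_{s\uparrow1}\limsup_j\int_{Q\setminus sQ}|w_j|\dd x=0$. No boundary values are prescribed. We call a continuous function $h$ of linear growth \textbf{freely $\A$-quasiconvex} if
\begin{equation}\label{free}
 h(A)\le\liminf_{j\to\infty}\int_Q h(A+w_j)\dd x
 \qquad\text{for all $A\in\R^N$ and all test sequences.}
\end{equation}

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. Let $f\colon\overline\Omega\times\R^N\to\R$ be a Carath\'eodory integrand with $|f(x,z)|\le C(1+|z|)$ such that
\begin{equation}\label{rec}
 f^\infty(x,z)=\lim_{x'\to x,\ z'\to z,\ t\to\infty}\frac{f(x',tz')}{t}
\end{equation}
exists and is continuous on $\overline\Omega\times\R^N$. Assume that $f(x,\cdot)$ is freely $\A$-quasiconvex for almost every $x$, and set
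\[
 \F(\mu)=\int_\Omega f\Bigl(x,\frac{\mathrm d\mu}{\mathrm d\Leb}\Bigr)\dd x
 +\int_{\overline\Omega}f^\infty\Bigl(x,\frac{\mathrm d\mu^s}{\mathrm d|\mu^s|}\Bigr)\dd|\mu^s| .
\]
Then $\F(\mu)\le\liminf_j\F(\mu_j)$ whenever $\mu_j\ws\mu$ in $\Mbf(\overline\Omega;\R^N)$, \eqref{constraint} holds, and $\frac{\mathrm d\mu}{\mathrm d|\mu|}\in\Lambda$ at $|\mu|$-almost every point of $\partial\Omega$. If $f$ does not depend on $x$, free $\A$-quasiconvexity is also necessary for this conclusion.

If $f\ge0$, the conclusion also holds with $\Omega$ in place of $\overline\Omega$, both in $\F$ and in the convergence, and with no condition on $\partial\Omega$.
\end{theorem}

For many operators, \eqref{free} is the usual cell inequality. Following Fonseca \& M\"uller \cite{FM99}, $h$ is \textbf{$\A$-quasiconvex} if $h(A)\le\int_Qh(A+w)\dd x$ for all $A$ and all smooth $Q$-periodic $w$ with $\A w=0$ and mean zero. We say that $\A$ is of \textbf{block type} if the unknown splits into blocks $v=(v^s)_s$ and
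\[
 \A v=\Bigl(\A_sv^s,\ \bigl(\nabla^{k-1}\partial_iv^s\bigr)_{i\notin J_s}\Bigr)_s .
\]
Here $\emptyset\ne J_s\subset\{1,\dots,d\}$, and $\A_s$ is a homogeneous operator of order $k$ in the variables $(x_i)_{i\in J_s}$, possibly zero, whose symbol has constant rank on $\R^{J_s}\setminus\{0\}$.

\begin{theorem}\label{block}
If $\A$ is of block type, then Theorem \ref{main} holds with $\A$-quasiconvexity in place of free $\A$-quasiconvexity.
\end{theorem}

A single block with $J_1=\{1,\dots,d\}$ gives all operators of constant rank. In particular, take $\A=\curl$ and let $\mu_j$ be the derivative of the extension by zero of $u_j\in\BV(\Omega;\R^m)$. The boundary part $u\otimes n_\Omega\,\mathcal H^{d-1}$ of the limit has rank at most one, so we recover \cite[Theorem 1.1]{R12}, including its boundary term.

Scalar blocks with $J_s=\{s\}$ and $\A_s=0$ give Tartar's operator $\A v=(\partial_iv^s)_{i\ne s}$. It does not have constant rank when $d\ge2$, and $\A$-quasiconvexity for it means separate convexity. Such operators also lead to a new statement in $\BV$: quasiconvexity is needed only in those entries of the gradient that fail to converge strongly.

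\begin{corollary}\label{bv}
Let $\emptyset\ne S\subset\{1,\dots,m\}\times\{1,\dots,d\}$ and let $\mathbb L\subset\R^{m\times d}$ be the space of matrices that vanish outside $S$. Let $f\colon\overline\Omega\times\R^{m\times d}\to[0,\infty)$ be a Carath\'eodory integrand of linear growth with continuous recession function \eqref{rec}. Suppose that for almost every $x$,
\[
 f(x,A)\le\int_Qf(x,A+\nabla\psi(y))\dd y
\]
for all $A\in\R^{m\times d}$ and all smooth $Q$-periodic $\psi$ with $\nabla\psi\in\mathbb L$. Then
\[
 u\mapsto\int_\Omega f(x,\nabla u)\dd x+\int_\Omega f^\infty\Bigl(x,\frac{\mathrm dD^su}{\mathrm d|D^su|}\Bigr)\dd|D^su|
\]
is lower semicontinuous along every sequence $u_j\ws u$ in $\BV(\Omega;\R^m)$ for which the entries of $Du_j$ outside $S$ belong to $L^1(\Omega)$ and converge there.
\end{corollary}

If $S$ is the diagonal, the hypothesis is convexity in each diagonal entry separately.

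The theorem in $\BV$ goes back to Ambrosio \& Dal Maso \cite{AD} and Fonseca \& M\"uller \cite{FM93}. Rindler gave a proof by Young measures in \cite{R12} and treated symmetric gradients in \cite{R11}. First-order constraints were considered by Ba\'ia, Chermisi, Matias \& Santos \cite{BCMS}, and constraints of any order by Arroyo-Rabasa, De Philippis \& Rindler \cite{ADR}. The associated Young measures were characterized by Arroyo-Rabasa \cite{AR} and Kristensen \& Rai\c{t}\u{a} \cite{KRa}. All of these results concern operators of constant rank. This condition allows one to project approximate solutions onto exact ones, and it is necessary for the underlying $L^p$-estimate \cite{GuR}.

Much less is known when the rank varies. Apart from Tartar's theorem on quadratic forms, the principal result is for the operator $(\partial_iv^s)_{i\ne s}$. It is due to M\"uller \cite{M} and Lee, M\"uller \& M\"uller \cite{LMM}, holds in $L^p$ for $1<p<\infty$, and rests on estimates for Haar projections adapted to that operator. Theorem \ref{block} contains its analogue for measures. Recently, Gennaioli \& Rindler \cite{GR} proved the Vanishing Mass Conjecture for all first-order operators. Their theorem describes pure concentrations of exact solutions, whereas here oscillations, concentrations and errors in the constraint occur together. To our knowledge, Theorem \ref{main} is the first criterion for general operators and non-quadratic integrands that involves only exact solutions.

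Although \eqref{free} is itself an inequality along sequences, Theorem \ref{main} cannot be reduced to it by correcting a given sequence. For Tartar's operator, bounded exact solutions generate only product measures, and \eqref{free} follows from Fubini's theorem. Approximate solutions generate all laminates, so in general they are far from every exact solution.

Our main observation is that it suffices to be close to exact solutions over a bounded range of scales, where this follows from compactness. We view a field as a martingale indexed by scale and cut the martingale into long blocks. On each block, compactness yields Jensen's inequality up to a small \emph{additive} error. Such errors cannot be summed, since the number of blocks is unbounded. By superposing independent copies of a block we make the error \emph{proportional to its energy}, and the energies are summable as long as the amplitude stays bounded. When the amplitude becomes large, an elliptic estimate shows that the martingale points almost into the wave cone. From then on the automatic convexity theorem of Kirchheim \& Kristensen \cite{KK} applies.

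Several ideas are taken from earlier work. Jensen's inequality is accumulated along a martingale in \cite{M,LMM}. The use of a positivity preserving semigroup to show that concentrations pass through the wave cone is due to \cite{GR}, where the heat flow is used. Sums of Hellinger distances as a measure of concentration are classical \cite{Kak}, and our superposition imitates the construction of infinitely divisible laws. The Young measure scheme follows \cite{R12}, singular points are treated as in \cite{ADR}, and Proposition \ref{periodic} uses the projection of \cite{FM99}.

We retain the hypothesis of \cite{R12} that $f^\infty$ exists. Remarks \ref{rem1} and \ref{rem2} show that periodic test fields do not suffice for general $\A$ and that \eqref{span} cannot be omitted. We do not determine all operators for which periodic test fields suffice.

Section \ref{s2} contains preliminaries and reduces Theorem \ref{block} to Theorem \ref{main}. The inequality for a single block is proved in Section \ref{s3}, and the martingale argument is given in Section \ref{s4}. Section \ref{s5} localizes Young measures. Section \ref{s6} derives the Jensen-type inequalities and the results stated above.

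\section{Setup}\label{s2}

\subsection{Notation}
We write $\Mbf$ for spaces of finite Radon measures and $\mu^s$ for the singular part of $\mu$ with respect to Lebesgue measure $\Leb$. Functions on the torus $\T^d$ are identified with $Q$-periodic functions. The constants in $\lesssim$ and $\approx$, and constants $C$ without subscript, depend only on the dimensions, on $\A$ and on the integrand. We write $\E[Z;G]=\E[Z1_G]$.

\begin{lemma}\label{compact}
Let $\sigma_j$ be bounded in $L^1(\T^d)$ and tend to zero in distributions. Let $\mathcal T$ be a Fourier multiplier that vanishes at $\xi=0$ and is given elsewhere by a smooth function, homogeneous of negative degree. Then $\mathcal T\sigma_j\to0$ in $L^1(\T^d)$.
\end{lemma}

\begin{proof}
The $L^1$-norms of the kernels of the dyadic pieces of $\mathcal T$ decay geometrically. Hence $\mathcal T$ is a norm limit on $L^1$ of finitely supported multipliers, for which the claim is clear.
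\end{proof}

\subsection{Integrands}
Let $\Ebf$ be the space of continuous $h\colon\R^N\to\R$ for which the limit $h^\infty$ in \eqref{rec} exists and is finite, normed by $\sup|h|/(1+|\cdot|)$. It is separable and its Lipschitz elements are dense. Hence $w\mapsto\int_Qh(w)\dd x$ is uniformly continuous on bounded subsets of $L^1(Q)$. For $h\in\Ebf$ and $\delta>0$,
\begin{equation}\label{hinf}
 |h(z)-h^\infty(z)|\le\delta|z|+C_\delta .
\end{equation}
A function is $\Lambda$-convex if it is convex on all lines with direction in $\Lambda$. By \eqref{span}, a $\Lambda$-convex function of linear growth is Lipschitz.

\begin{theorem}[{\cite[Theorem 1.1]{KK}}]\label{KK}
Assume \eqref{span}, and let $g\colon\R^N\to\R$ be $\Lambda$-convex and positively $1$-homogeneous. For every $z_0\in\Lambda$ there is a linear function $\Theta\le g$ with $\Theta(z_0)=g(z_0)$.
\end{theorem}

Let $h\in\Ebf$ be $\Lambda$-convex and let $Z$ be an integrable random vector. Applying the theorem to $h^\infty$ at a point of $\Lambda$ nearest to $\E Z$ gives
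\begin{equation}\label{almost}
 \E h^\infty(Z)\ge h^\infty(\E Z)-C\dist(\E Z,\Lambda).
\end{equation}

\subsection{Young measures}
We use the following facts from \cite{KR}; see also \cite[Theorem 2.2 and Proposition 2.4]{R12}. If $\mu_j\ws\mu$ in $\Mbf(\overline\Omega;\R^N)$, then a subsequence \textbf{generates} a generalized Young measure $(\nu_x,\lambda,\nu_x^\infty)$. Here $\nu_x$ and $\nu_x^\infty$ are probability measures on $\R^N$ and on its unit sphere, $x\mapsto\dpr{|\cdot|,\nu_x}$ is integrable, and $\lambda=\lambda^a\Leb+\lambda^s$ is a finite positive measure on $\overline\Omega$. Put
\[
 T_x(h)=\dpr{h,\nu_x}+\lambda^a(x)\dpr{h^\infty,\nu_x^\infty},\qquad h\in\Ebf .
\]
For every Carath\'eodory integrand of linear growth with continuous recession function \eqref{rec},
\begin{equation}\label{repr}
 \F(\mu_j)\to\int_\Omega T_x(f(x,\cdot))\dd x+\int_{\overline\Omega}\dpr{f^\infty(x,\cdot),\nu_x^\infty}\dd\lambda^s .
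\end{equation}
In particular,
\begin{equation}\label{bary}
 \mu=T_x(\id)\,\Leb+\dpr{\id,\nu_x^\infty}\,\lambda^s .
\end{equation}
We also need the following structure theorem, which has no rank hypothesis.

\begin{theorem}[{\cite[Theorem 1.1]{DR}}]\label{DR}
If a vector Radon measure $\gamma$ solves a constant-coefficient system $\sum_{|\alpha|\le k}B_\alpha\partial^\alpha\gamma=0$ in an open set, then $\frac{\mathrm d\gamma}{\mathrm d|\gamma|}$ lies in the wave cone of the principal part $|\gamma^s|$-almost everywhere.
\end{theorem}

\subsection{Quasiconvexity}
Let $h\in\Ebf$ be freely $\A$-quasiconvex. Testing with $\chi(jx\cdot\xi)z$, where $\Ab(\xi)z=0$ and $\chi$ is smooth and periodic with mean zero, shows that $h$ is $\Lambda$-convex. Thus $h$ is Lipschitz. Its mollifications converge to $h$ uniformly, belong to $\Ebf$, and are freely $\A$-quasiconvex by Fatou's lemma. They are also \textbf{regular}, by which we mean that they are smooth with bounded derivatives of orders one, two and three.

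The next result reduces Theorem \ref{block} to Theorem \ref{main}.

\begin{proposition}\label{periodic}
If $\A$ is of block type, then $h\in\Ebf$ is freely $\A$-quasiconvex if and only if it is $\A$-quasiconvex.
\end{proposition}

\begin{proof}
For necessity, test with $w(j\,\cdot)$. For sufficiency, let $(w_j)$ be a test sequence and $\eps>0$. By uniform continuity it is enough to find smooth periodic solutions $\tilde w_j$ of mean zero with $\limsup_j\|w_j-\tilde w_j\|_{L^1(Q)}\le C\eps$. We do so block by block.

For $i\notin J_s$, the function $\partial_iw_j^s$ is a polynomial of degree at most $k-2$ (zero if $k=1$) that tends to zero. After subtracting polynomials of degree at most $k-1$ that tend to zero, we may thus assume that $w^s_j$ depends only on $(x_i)_{i\in J_s}$. We work in these variables. Choose a smooth cut-off $\zeta$, compactly supported in the cube, with $\limsup_j\|(1-\zeta)w^s_j\|_{L^1}\le\eps$. Extend $u_j=\zeta w^s_j$ periodically. Then
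\[
 \A_su_j=\sum_{|\beta|<k}\partial^\beta\sigma_{j,\beta},
\]
where $\sigma_{j,\beta}$ is the product of $w_j^s$ with a fixed smooth compactly supported matrix. Let $\tilde w_j^s$ have mean zero and Fourier coefficients $(I-\Ab_s(\xi)^\dagger\Ab_s(\xi))\hat u_j(\xi)$ for $\xi\ne0$. This field is smooth and $\A_s$-free. Since $\Ab_s$ has constant rank, its pseudoinverse $\Ab_s^\dagger$ is smooth and homogeneous of degree $-k$. Lemma \ref{compact} and $\int u_j\to0$ give $u_j-\tilde w_j^s\to0$ in $L^1$.
\end{proof}

\section{Superposition and a G\aa rding inequality}\label{s3}

\subsection{Energies and Poisson weights}
On any Euclidean space let $V(z)=\sqrt{1+|z|^2}-1$. This function is convex, $V(z)\approx\min(|z|,|z|^2)$, and for $c\ge0$ and $0<\kappa\le1$,
\begin{equation}\label{V}
\begin{gathered}
 V(cz)\le\max(c,c^2)V(z),\qquad V(z+z')\le2V(z)+2V(z'),\\
 |z|\le\kappa+C\kappa^{-1}V(z).
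\end{gathered}
\end{equation}
Write $R_h(A,z)=h(A+z)-h(A)-Dh(A)z$. If $h$ is regular, Taylor's formula gives $|R_h(A,z)|\lesssim V(z)$ and
\begin{align}
 |R_h(A,z)-R_h(A',z)|&\lesssim|A-A'|V(z),\label{R1}\\
 |R_h(A,z)-R_h(A,z-z')|&\lesssim|z'|\min(1,|z|+|z'|)\lesssim\kappa V(z)+\kappa^{-1}V(z').\label{R2}
\end{align}
For an integrable random vector $Z$ and independent centered $Z_i$,
\begin{equation}\label{sum}
 \E V(Z-\E Z)\le4\,\E V(Z),\qquad \E V\Bigl(\sum_iZ_i\Bigr)\lesssim\sum_i\E V(Z_i).
\end{equation}
The first bound follows from \eqref{V} and Jensen's inequality. The second follows from $R_V(A,z)\lesssim V(z)$ by adding one term at a time.

Let $p_t(x)=c_d\,t(t^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel and $P_tw=p_t*w$. We have $p_s*p_t=p_{s+t}$, $p_s\approx p_1$ for $1/2\le s\le2$, and
\begin{equation}\label{P}
\begin{gathered}
 p_t(x+y)\lesssim(1+|y|/t)^{d+1}p_t(x),\qquad |\nabla^ap_t|\le C_at^{-a}p_t,\\
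 p_s\le(t/s)^dp_t\quad\text{for }s\le t.
\end{gathered}
\end{equation}
For a bounded function $w$ on $\R^d$ set $[w]=\int V(w)p_1\dd x$. By Jensen's inequality and $p_{1+t}\lesssim p_1$,
\begin{equation}\label{conv}
 [\Phi*w]\lesssim\max(c,c^2)[w]\qquad\text{if $|\Phi|\le cp_t$ for some $t\le1$.}
\end{equation}

\subsection{An inequality with an additive error}
Fix the bounded probability density $\varphi=4\int_{1/2}^{3/4}s^{-d}1_{sQ}\dd s$.

\begin{lemma}\label{additive}
Let $h\in\Ebf$ be freely $\A$-quasiconvex, $L>0$ and $\kappa\in(0,1)$. There are finitely many $\psi_a\in C_c^\infty(Q)$ and a constant $C_*$, and for every $\kappa'>0$ a constant $C'$, such that
\[
 \int_Q\varphi\,h(A+w)\dd x-h(A)\ge-\kappa-\mathcal E(w)
\]
for all $|A|\le L$ and $w\in C^\infty(\overline Q;\R^N)$, where
\[
 \mathcal E(w)=\kappa\int_QV(w)+C_*\sum_aV\Bigl(\int_Q\psi_aw\Bigr)+\kappa'\int_QV(\nabla w)+C'\int_QV(\A w).
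\]
\end{lemma}

\begin{proof}
Let $\mathcal N=\{w\in L^1(Q;\R^N):\A w=0\}$, and let $\|\cdot\|$ be the norm of $L^1(Q)$. We first claim that for suitable $\psi_a$,
\begin{equation}\label{exact}
 \int\varphi\,h(A+w)-h(A)+\kappa(1+\|w\|)+\sum_a\Bigl|\int\psi_aw\Bigr|\ge0
\end{equation}
whenever $|A|\le L$ and $w\in\mathcal N$. Let $(\chi_a)\subset C_c^\infty(Q)$ be dense in $C_0(Q)$. If the claim fails, there are $A_j\to A$ and $w_j\in\mathcal N$ violating \eqref{exact} with $\psi_a=j\chi_a$, $a\le j$. As $h$ is Lipschitz, $j|\int\chi_aw_j|\lesssim\|w_j\|$ for $a\le j$. Thus $w_j/(1+\|w_j\|)\ws0$ in $\Mbf(Q;\R^N)$.

Suppose that $\|w_j\|\to\infty$ along a subsequence. By Theorem \ref{KK} and \eqref{hinf} there is a linear $\Theta$ with $h(A_j+z)\ge\Theta(z)-\delta|z|-C_{\delta,L}$ for every $\delta>0$. Since $\varphi\in C_c(Q)$, we get $\liminf_j\|w_j\|^{-1}\int\varphi\,h(A_j+w_j)\ge0$, a contradiction.

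Hence $(w_j)$ is bounded. Mollify it on $\frac78Q$, with $L^1$-error tending to zero, and pass to a subsequence along which $|w_j|\Leb$ converges weakly* there. For all but countably many $s\in(1/2,3/4)$ the limit does not charge $\partial(sQ)$, and then $w_j(s\,\cdot)$ is a test sequence. By \eqref{free} and Fatou's lemma in $s$, we have $\liminf_j\int\varphi\,h(A+w_j)\ge h(A)$. This is again a contradiction, so \eqref{exact} holds.

Next, for every $\delta>0$,
\[
 \dist_{L^1}(w,\mathcal N)\le\delta(\|w\|+\|\nabla w\|)+C_\delta\|\A w\|,\qquad w\in C^\infty(\overline Q;\R^N).
\]
Otherwise there would be a sequence, bounded in $W^{1,1}(Q)$ and at distance one from $\mathcal N$, with $\|\A w_j\|\to0$, contrary to Rellich's theorem. The left side of \eqref{exact} is Lipschitz in $w\in L^1$, uniformly in $A$. So for any $\kappa'\in(0,\kappa)$ and all smooth $w$ it is at least $-\kappa'(\|w\|+\|\nabla w\|)-C'\|\A w\|$. Finally, use $|z|\le1+V(z)$ for $w$ and $\nabla w$, and the last inequality in \eqref{V} for the other terms. This proves the lemma with $6\kappa$ in place of $\kappa$.
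\end{proof}

\subsection{Removing the additive error}

\begin{proposition}[G\aa rding inequality]\label{garding}
Let $h\in\Ebf$ be regular and freely $\A$-quasiconvex, and let $L,\eps>0$. There are $\delta_0\in(0,1)$ and $C_1$, and for every $\eps'>0$ a constant $C_2$, such that
\[
 \int R_h(A,w)p_s\dd x\ge-\eps[w]-C_1[P_\delta w]-\eps'[\nabla w]-C_2[\A w]
\]
whenever $|A|\le L$, $s\in[1/2,1]$, $\delta\in(0,\delta_0]$, and $w\colon\R^d\to\R^N$ is smooth, bounded with all its derivatives, and satisfies $\int wp_s\dd x=0$.
\end{proposition}

\begin{proof}
Denote the left side by $I$. We may assume $[w]>0$. Let $\kappa,r\in(0,1)$ and $\kappa'>0$ be parameters, and take $\mathcal E$ from Lemma \ref{additive}.

\emph{Step 1: A random piece of $w$.} Let $Y$ have density $p_s$ and set
\[
 \bar w(x)=\E w(Y+rx),\qquad \omega(x)=w(Y+rx)-\bar w(x),\qquad x\in\overline Q .
\]
By \eqref{P}, $|p_s(\cdot-rx)-p_s|\lesssim rp_s$. Hence $|\bar w(x)|\lesssim r\int|w|p_s$, and so $V(\bar w(x))\lesssim r[w]$. Using \eqref{R2} with parameter $\sqrt r$, we obtain
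\begin{equation}\label{piece}
 \E V(\omega(x))\lesssim[w],\qquad \E R_h(A,\omega(x))\le I+C\sqrt r\,[w].
\end{equation}
For $\psi\in C_c^\infty(Q)$ put $\psi^r(y)=r^{-d}\psi(-y/r)$. Then
\[
 \int\psi(x)w(Y+rx)\dd x=(\psi^r*P_\delta w)(Y)+\bigl((\psi^r-P_\delta\psi^r)*w\bigr)(Y).
\]
Both $|\psi^r|$ and $|(-\Delta)^{1/2}\psi^r|$ are bounded by $C_{\psi,r}p_1$. Since $\psi^r-P_\delta\psi^r=\int_0^\delta P_t(-\Delta)^{1/2}\psi^r\dd t$, it follows that $|\psi^r-P_\delta\psi^r|\le C_{\psi,r}\delta p_1$. Now \eqref{conv} and the first part of \eqref{sum} give
\begin{equation}\label{Eomega}
 \E\,\mathcal E(\omega)\lesssim\kappa[w]+C_{L,\kappa,r}\bigl([P_\delta w]+\delta[w]\bigr)+\kappa'[\nabla w]+C'[\A w].
\end{equation}

\emph{Step 2: Superposition.} Let $n=\lceil\kappa^{2/3}/[w]\rceil$. Take independent copies $\omega_1,\dots,\omega_n$ of $\omega$ and put $S_i=\omega_1+\dots+\omega_i$, $S_0=0$. For $i<n$, \eqref{sum} and \eqref{piece} give $\E V(S_i(x))\lesssim\kappa^{2/3}$, and therefore $\E|S_i(x)|\lesssim\kappa^{1/3}$. The $\omega_i(x)$ are independent and centered, so \eqref{R1} and \eqref{piece} yield
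\begin{align*}
 \E h(A+S_n(x))-h(A)&=\sum_{i<n}\E R_h\bigl(A+S_i(x),\omega_{i+1}(x)\bigr)\\
 &\le n\bigl(I+C(\sqrt r+\kappa^{1/3})[w]\bigr).
\end{align*}
Every term of $\mathcal E$ applies $V$ to a linear function of the field. Hence $\E\,\mathcal E(S_n)\lesssim n\,\E\,\mathcal E(\omega)$ by \eqref{sum}. Apply Lemma \ref{additive} to $S_n$, take expectations, and divide by $n$. Since $\kappa/n\le\kappa^{1/3}[w]$, we get
\[
 I\ge-C(\sqrt r+\kappa^{1/3})[w]-C\,\E\,\mathcal E(\omega).
\]
In view of \eqref{Eomega}, it remains to choose first $\kappa$ and $r$, then $\delta_0$, and finally $\kappa'$.
\end{proof}

\section{Martingales, oscillation and concentration}\label{s4}

\subsection{The martingale of a periodic field}
Throughout this section $W=(v,g)$ is a smooth field on $\T^d$, with $v$ taking values in $\R^N$, such that for some $\eta\in(0,1]$ and $M\ge1$,
\begin{equation}\label{standing}
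 \A_\eta W:=\A v-\eta\sum_{|\alpha|=k}\partial^\alpha g_\alpha=0,\qquad
 \rho:=\sqrt{1+|W|^2},\qquad\int_{\T^d}\rho\dd x\le M .
\end{equation}
Let $X_0,Y_1,Y_2,\dots$ be independent, where $X_0$ is uniform in $Q$ and $Y_i$ has density $p_{2^{-i}}$. Put $X_i=X_0+Y_1+\dots+Y_i$. Let $\G_i$ be the associated filtration and $\E_i$ the conditional expectation. The limit $X_\infty$ exists almost surely, and $X_\infty-X_i$ has density $p_{2^{-i}}$. Modulo $\mathbb Z^d$, the point $X_\infty$ is uniform and independent of $(Y_i)_{i\ge1}$.

Every smooth periodic function $u$ defines a bounded martingale
\[
 u_i=(P_{2^{-i}}u)(X_i)=\E_iu_\infty,\qquad u_\infty=u(X_\infty).
\]
Set $u^{(n)}(y)=u(X_n+2^{-n}y)$. For $a\ge1$, the variable $u_{n+a}$ is the value of $P_{2^{-a}}u^{(n)}$ at $2^n(X_{n+a}-X_n)$. This point is independent of $\G_n$ and has density $p_{1-2^{-a}}$. Thus
\begin{equation}\label{dictionary}
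 \E_nV(u_{n+a})\approx[P_{2^{-a}}u^{(n)}].
\end{equation}
The same holds for linear combinations of such functions with $\G_n$-measurable coefficients.

We also use the measure $\tP=\rho_\infty\PP$, of mass at most $M$, and write $\tE$ for its integral. For a stopping time $\sigma$ and $G\in\G_\sigma$ we have $\tP(G)=\E[\rho_\sigma;G]$. Define
\[
 \theta_i=W_i/\rho_i,\qquad D_i=\dist(v_i/\rho_i,\Lambda),\qquad H_i=\bigl(\sqrt{\rho_{i+1}}-\sqrt{\rho_i}\bigr)^2 .
\]
Then $|\theta_i|\le1$, $D_i\le1$ and $|D_i-D_n|\le|\theta_i-\theta_n|$. Moreover, $\theta_i$ is a $\tP$-martingale. Its increments are orthogonal, so
\begin{equation}\label{theta}
 \sum_{n\ge0}\tE|\theta_{n+a}-\theta_n|^2\le aM .
\end{equation}
Given a level $L\ge1$, a block length $\ell\in\N$ and an offset $b\in\{0,\dots,\ell-1\}$, set
\begin{equation}\label{tau}
 \tau=\inf\{n\in b+\ell\N_0:\rho_n>L\},\qquad\inf\emptyset=\infty .
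\end{equation}
By Doob's inequality, $\PP(\tau<\infty)\le M/L$.

\subsection{Bounded amplitudes}

\begin{lemma}\label{low}
Let $h\in\Ebf$ be regular and freely $\A$-quasiconvex. Given $M,L,\eps$, there are $\ell$ and $\eta_0>0$ with the following property. For every field \eqref{standing} with $\eta\le\eta_0$ there is an offset $b$ such that $\E h(v_\tau)\ge\E h(v_b)-\eps$.
\end{lemma}

\begin{proof}
The numbers $e_n=\E V(W_n)$ are nondecreasing and lie in $[0,M]$. We have $R_V\ge0$ everywhere, and $V(z)\le C_LR_V(A,z)$ for $|A|\le L$. Hence
\[
 \E[V(W_{n+a}-W_n);\rho_n\le L]\le C_L(e_{n+a}-e_n).
\]
Apply Proposition \ref{garding} with a parameter $\eps_1$ in place of $\eps$. Choose $m$ with $2^{-m}\le\delta_0$, and let $\ell>m$. Since $\sum_{n\ge0}(e_{n+m}-e_n)\le mM$, there is an offset $b$ with
\[
 \sum_{n\in b+\ell\N_0}(e_{n+m}-e_n)\le\frac{mM}\ell,\qquad\sum_{n\in b+\ell\N_0}(e_{n+\ell+1}-e_n)\le2M ;
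\]
the second bound holds for every offset. By the martingale property,
\[
 \E h(v_\tau)-\E h(v_b)=\sum_{n\in b+\ell\N_0}\E[R_h(v_n,v_{n+\ell}-v_n);n<\tau].
\]
Fix such an $n$ and condition on $\G_n$. On $\{n<\tau\}$ we have $|v_n|\le\rho_n\le L$. Put
\[
 w=P_{2^{-\ell}}v^{(n)}-v_n,\qquad s=1-2^{-\ell},\qquad\delta=2^{-m}-2^{-\ell}.
\]
Then $\int wp_s=0$ and $\E_nR_h(v_n,v_{n+\ell}-v_n)=\int R_h(v_n,w)p_s$. The field $w$ is the first component of $P_{2^{-\ell-1}}U$, where $U=P_{2^{-\ell-1}}W^{(n)}-W_n$ solves $\A_\eta U=0$. By \eqref{P} and \eqref{conv},
\[
 [w]\lesssim[U],\qquad[\nabla w]\le C_\ell[U],\qquad[\A w]\le C_\ell\,\eta[U].
\]
By \eqref{dictionary}, $[U]\lesssim\E_nV(W_{n+\ell+1}-W_n)$ and $[P_\delta w]\lesssim\E_nV(W_{n+m}-W_n)$. Summing the G\aa rding inequalities gives
\[
 \E h(v_\tau)-\E h(v_b)\ge-C_LM\Bigl(\eps_1+C_1\frac m\ell+C_\ell\,\eps'+C_2C_\ell\,\eta\Bigr).
\]
Choose $\eps_1$, which fixes $m$ and $C_1$. Then choose $\ell$, then $\eps'$, which fixes $C_2$, and finally $\eta_0$.
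\end{proof}

\subsection{Large amplitudes}
Away from the wave cone, the fluctuations of the amplitude $\rho_i$ are controlled by those of the direction $\theta_i$.

\begin{lemma}[Ellipticity]\label{elliptic}
For every $\delta\in(0,1)$ there are $\eta_\delta>0$ and $C_\delta$ such that, if $\eta\le\eta_\delta$,
\[
 \sum_{i\ge0}\E[H_i;D_i\ge2\delta]\le C_\delta M .
\]
\end{lemma}

\begin{proof}
Let $m\ge1$ be an integer, to be fixed at the end, and put $t=2^{-m-2}$.

\emph{Step 1: An interior estimate.} Condition on $\G_n$ and assume $D_n\ge\delta$. Let $\Ab_\eta$ be the symbol of $\A_\eta$ and put $q(\xi)=\Ab_\eta(\xi)\theta_n$. By compactness, $|q(\xi)|\ge c_\delta|\xi|^k$ with $c_\delta>0$, provided $\eta_\delta$ is small. The periodic functions
\[
 u=\frac{P_t\rho^{(n)}}{\rho_n}-1,\qquad U=\frac{P_t(W^{(n)}-\rho^{(n)}\theta_n)}{\rho_n}
\]
satisfy $\A_\eta(u\theta_n+U)=0$. Fix a real even Schwartz function $\Phi$ with $\hat\Phi=1$ near the origin. Comparing Fourier coefficients, we find for $u'=P_tu$ that
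\[
 u'=\Phi*u'+\Phi'*U,\qquad
 \widehat{\Phi'}(\xi)=-(1-\hat\Phi(\xi))\,e^{-2\pi t|\xi|}\,\frac{q(\xi)^T\Ab_\eta(\xi)}{|q(\xi)|^2}.
\]
The Schwartz seminorms of $\Phi'$ are bounded in terms of $\delta$ and $m$. So $[\Phi'*U]\le C_{\delta,m}[U]$ by \eqref{conv}.

Let $Y=2^n(X_{n+m}-X_n)$ and $Y'=2^nY_{n+m+1}$. They are independent, with densities $p_{1-2^{-m}}$ and $p_{2t}$. The variable
\[
 Z=(\rho_{n+m+1}-\rho_{n+m})/\rho_n
\]
equals $u'(Y+Y')-u'(Y)$ minus its conditional mean given $Y$. Hence, writing $u''=\Phi*u'$ and using \eqref{sum},
\[
 \E_nV(Z)\lesssim\E_nV\bigl(u''(Y+Y')-u''(Y)\bigr)+C_{\delta,m}[U].
\]
For $|y|\le1$ we have $|\Phi(\cdot+y)-\Phi|\lesssim|y|p_1$, and so $[u''(\cdot+y)-u'']\lesssim|y|[u]$. Also, $\int_{|y|\le1}|y|p_{2t}\dd y\lesssim m2^{-m}$. For $|y|>1$ we have $p_{2t}(y)\lesssim2^{-m}p_1(y)$, so the event $\{|Y'|>1\}$ contributes at most $C2^{-m}[u'']\lesssim2^{-m}[u]$. Altogether,
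\begin{equation}\label{interior}
 \E_nV(Z)\le Cm2^{-m}[u]+C_{\delta,m}[U].
\end{equation}

\emph{Step 2: Passing to the $H_i$.} Put
\[
 a=\rho_{n+m+2}/\rho_n,\qquad a'=\rho_{n+m}/\rho_n,\qquad\vartheta=|\theta_{n+m+2}-\theta_n| .
\]
By \eqref{dictionary}, $[u]\approx\E_nV(a-1)\approx\E_n(\sqrt a-1)^2$ and $[U]\approx\E_nV(a\vartheta)$. For $0<\kappa\le1$,
\[
 V(a\vartheta)\lesssim\kappa(\sqrt a-1)^2+\kappa^{-1}a\vartheta^2 .
\]
Indeed, $V(a\vartheta)\le a\vartheta^2$ if $a\le2$, and $V(a\vartheta)\le a\vartheta\le\kappa a+\kappa^{-1}a\vartheta^2$ if $a>2$. Taking $\kappa$ small in terms of $\delta$ and $m$, we deduce from \eqref{interior} that
\[
 \E_nV(Z)\le Cm2^{-m}\E_n(\sqrt a-1)^2+C_{\delta,m}\E_n[a\vartheta^2].
\]
Distinguishing the cases $a'\ge1/2$ and $a'<1/2$, and using \eqref{V} in the second,
\[
 H_{n+m}/\rho_n\le\min(|Z|,Z^2/a')\lesssim2^{m/2}V(Z)+2^{-m/2}(\sqrt{a'}-1)^2 .
\]
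By the Cauchy--Schwarz inequality, both $\rho_n(\sqrt a-1)^2$ and $\rho_n(\sqrt{a'}-1)^2$ are at most $(m+2)\sum_{i=n}^{n+m+1}H_i$. Thus, on $\{D_n\ge\delta\}$,
\begin{equation}\label{decay}
 \E_nH_{n+m}\le Cm^22^{-m/2}\sum_{i=n}^{n+m+1}\E_nH_i+C_{\delta,m}\E_n[\rho_{n+m+2}\vartheta^2].
\end{equation}

\emph{Step 3: Absorption.} Let $c_i=\min(1,(D_i/\delta-1)^+)$ and $\Sigma=\sum_i\E[c_i^2H_i]$. This sum dominates the one in the statement. It is finite, because $H_i\le(\rho_{i+1}-\rho_i)^2$ and the martingale $\rho_i$ is bounded. Since $\E_iH_i\le2\rho_i$, we have $\E H_i\le2M$ and, for $i\ge n$,
\[
 \E[(c_i-c_n)^2H_i]\le2\delta^{-2}\,\tE|\theta_i-\theta_n|^2 .
\]
Multiply \eqref{decay} by $c_n^2$, take expectations and sum over $n$. By the last bound and \eqref{theta}, we may replace each $c_n^2H_i$ by $c_i^2H_i$ on both sides, at the cost of factors $2$ and an error $C_{\delta,m}M$. We arrive at
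\[
 \Sigma\le Cm^32^{-m/2}\,\Sigma+C_{\delta,m}M .
\]
As $C$ does not depend on $m$, the lemma follows by taking $m$ large.
\end{proof}

The walk $X_i$ has long jumps, so we need to bound how far $\rho_i$ can overshoot $L$.

\begin{lemma}[Overshoot]\label{overshoot}
Given $M,L,\ell,\eps$, there is an integer $K>L$ such that, for every field \eqref{standing} and every offset,
\[
 \tP(\rho_i>K\text{ for some finite }i\le\tau)\le\eps .
\]
\end{lemma}

\begin{proof}
Choose $R$ with $\int_{|y|>R}p_1\le\eps/(2M)$. By \eqref{P} there is $\Gamma\ge1$ such that $P_t\rho(x)\le\Gamma P_t\rho(x')$ whenever $|x-x'|\le Rt$. For $x\in\T^d$ let $\iota(x)$ be the first $n\in b+\ell\N_0$ with $P_{2^{-n}}\rho(x)>\Gamma L$. With the conventions $2^{-\infty}=0$ and $P_0\rho=\rho$,
\[
 P_{2^{-\iota(x)}}\rho(x)\le K_0:=C2^{d\ell}(\Gamma L+M).
\]
For $\iota(x)=\infty$ this follows by continuity. Otherwise use the last inequality in \eqref{P} to compare with the preceding index or, if $\iota(x)=b$, with $P_1\rho\lesssim M$.

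Put $\iota=\iota(X_\infty)$. The pair $(\iota,\rho_\infty)$ is independent of $(Y_i)$. So the event $B=\{\iota<\infty,\ |X_\infty-X_\iota|>R2^{-\iota}\}$ has $\tP(B)\le\eps/2$. Outside $B$ we have $\tau\le\iota$ and $\rho_\iota\le\Gamma K_0$.

Let $K>2\Gamma K_0$. Let $\sigma$ be the first time with $\rho_i>K$, and $\sigma'$ the first later time with $\rho_i<2\Gamma K_0$. Outside $B$, the event in the statement implies $\sigma'<\infty$; if $\iota=\infty$, this uses $\rho_i\to\rho_\infty$. Finally,
\[
 \tP(\sigma'<\infty)=\E[\rho_{\sigma'};\sigma'<\infty]\le2\Gamma K_0\,\PP(\sigma<\infty)\le2\Gamma K_0M/K,
\]
which is at most $\eps/2$ for large $K$.
\end{proof}

\begin{lemma}[Passage through the wave cone]\label{cone}
Let $W^j$ satisfy \eqref{standing} with a common $M$ and with $\eta_j\to0$, and let $\delta\in(0,1)$. There are a subsequence and a number $L_0$ such that, for all integers $L\ge L_0$ and $\ell\ge1$ and all offsets $b_j$,
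\[
 \limsup_{j\to\infty}\E[\dist(v^j_\tau,\Lambda);\tau<\infty]\le(3M+7)\delta .
\]
\end{lemma}

\begin{proof}
We omit the index $j$ on random variables. For $L\in\N$ let $\sigma_L=\inf\{i\ge0:\rho_i>L\}$ and
\[
 a_j(L)=\tP(\sigma_L=\infty)+\tE\sum_{i<\sigma_L}|\theta_{i+1}-\theta_i|^2+\E\sum_{i<\sigma_L}H_i1_{\{D_i\ge2\delta\}} .
\]
Each of the three terms is nondecreasing in $L$. By \eqref{theta} and Lemma \ref{elliptic}, they are bounded uniformly in $L$ and in large $j$. Pass to a subsequence with $a_j(L)\to a(L)$ for all $L$, and choose $L_0$ with $\sup a-a(L_0)<\delta^3$.

Given $L\ge L_0$ and $\ell$, take $K$ from Lemma \ref{overshoot} with $\eps=\delta$. For large $j$, each of the three terms increases by less than $\delta^3$ between $L$ and $4K$. Define
\begin{align*}
 G&=\{\tau<\infty,\ \rho_i\le K\text{ for all }i\le\tau,\ D_\tau\ge3\delta\}\in\G_\tau,\\
 \sigma&=\inf\{i\ge\tau:D_i<2\delta\text{ or }\rho_i>4K\}.
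\end{align*}
On $G$ we have $\sigma_L\le\tau\le\sigma\le\sigma_{4K}$. We cover $G$ by three events.

First, $G\cap\{\sigma=\infty\}$ is contained in $\{\sigma_L<\infty=\sigma_{4K}\}$, which has $\tP$-measure at most $\delta^3$.

Second, on $G\cap\{\sigma<\infty,\ D_\sigma<2\delta\}$ we have $|\theta_\sigma-\theta_\tau|\ge\delta$. By orthogonality, $\tE[|\theta_\sigma-\theta_\tau|^2;G]\le\delta^3$. So this event has $\tP$-measure at most $\delta$.

Third, let $\Psi(t)=((\sqrt t-\sqrt K)^+)^2$. For $t,t'>0$,
\[
 R_\Psi(t,t'-t)\le(\sqrt{t'}-\sqrt t)^2 .
\]
Indeed, for $t<K$ the left side equals $\Psi(t')$. For $t\ge K$, comparison with $(\sqrt{\,\cdot\,}-\sqrt K)^2$ bounds it by $\sqrt{K/t}\,(\sqrt{t'}-\sqrt t)^2$. We have $\Psi(\rho_\tau)=0$ on $G$, and $\Psi(t)\ge t/4$ for $t\ge4K$. Since $D_i\ge2\delta$ for $\tau\le i<\sigma$,
\[
 \tP(G,\ \sigma<\infty,\ \rho_\sigma>4K)\le4\,\E[\Psi(\rho_\sigma);G]\le4\,\E\Bigl[\sum_{\tau\le i<\sigma}H_i;G\Bigr]\le4\delta^3 .
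\]

Hence $\tP(G)\le6\delta$. By the choice of $K$,
\[
 \E[\dist(v_\tau,\Lambda);\tau<\infty]=\tE[D_\tau;\tau<\infty]\le3\delta M+\delta+\tP(G),
\]
and the lemma follows.
\end{proof}

\subsection{Approximate solutions on the torus}

\begin{proposition}\label{core}
Let $v^j\in C^\infty(\T^d;\R^N)$ converge weakly* as measures to a constant $A$. Assume $\A v^j=\sum_{|\alpha|=k}\partial^\alpha g^j_\alpha$ with smooth $g^j\to0$ in $L^1(\T^d)$. Then, for every freely $\A$-quasiconvex $h\in\Ebf$,
\[
 h(A)\le\liminf_{j\to\infty}\int_{\T^d}h(v^j)\dd x .
\]
\end{proposition}

\begin{proof}
We may assume that $h$ is regular and that the lower limit is a limit. With $\eta_j=\|g^j\|_{L^1}+1/j$, the fields $W^j=(v^j,g^j/\eta_j)$ satisfy \eqref{standing} for large $j$, with a common $M$. Fix $\delta\in(0,1)$ and pass to the subsequence of Lemma \ref{cone}. Take an integer $L\ge L_0$ with $C_\delta/L\le\delta$, where $C_\delta$ is the constant in \eqref{hinf}. Then choose $\ell$ and, for large $j$, offsets $b=b_j$ by Lemma \ref{low} with $\eps=\delta$.

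On $\{\tau<\infty\}$, apply \eqref{almost} conditionally on $\G_\tau$ and use \eqref{hinf} twice:
\[
 \E[h(v^j_\infty)\,|\,\G_\tau]\ge h(v^j_\tau)-C\dist(v^j_\tau,\Lambda)-2\delta\rho_\tau-2C_\delta .
\]
On $\{\tau=\infty\}$ we have $v^j_\tau=v^j_\infty$. Since $\PP(\tau<\infty)\le M/L$, Lemmas \ref{cone} and \ref{low} give, for large $j$,
\[
 \int_{\T^d}h(v^j)\dd x=\E h(v^j_\infty)\ge\E h(v^j_\tau)-CM\delta\ge\E h(v^j_b)-CM\delta .
\]
For each of the finitely many offsets, $P_{2^{-b}}v^j\to A$ uniformly. Thus $\E h(v^j_b)\to h(A)$, and we let $\delta\downarrow0$.
\end{proof}

\section{Localization}\label{s5}

The following is the localization principle at regular points of \cite{R12,ADR}, adapted to the constraint \eqref{constraint}.

\begin{proposition}\label{local}
Let $\mu_j$ satisfy \eqref{constraint} and generate $(\nu_x,\lambda,\nu_x^\infty)$. For almost every $x_0\in\Omega$ there are $u^n\in C^\infty(2Q;\R^N)$ with the following properties, where $A_0=T_{x_0}(\id)$.
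\begin{enumerate}
\item[(i)] $h(u^n)\Leb\ws T_{x_0}(h)\Leb$ in $\Mbf(2Q)$ for all $h\in\Ebf$.
\item[(ii)] For every $\zeta\in C_c^\infty(Q)$, the periodic extensions from $Q$ of $v^n=A_0+\zeta(u^n-A_0)$ satisfy the hypotheses of Proposition \ref{core} with $A=A_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to work in a subdomain compactly contained in $\Omega$. There we may assume that $\mu_j$ and $g_{j,\alpha}$ are smooth. Indeed, mollification at sufficiently small scales preserves \eqref{constraint}, and it preserves the Young measure by Reshetnyak's continuity theorem (see \cite{KR}).

Fix a countable dense subset of $\Ebf$ containing $|\cdot|$. Let $x_0$ be a Lebesgue point of all $g_\alpha$, and of $x\mapsto T_x(h)$ for all $h$ in this set, such that $r^{-d}\lambda^s(B(x_0,r))\to0$ as $r\downarrow0$. Almost every point qualifies. For such $h$ and for $\psi\in C_c(\R^d)$, \eqref{repr} gives
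\[
 \lim_{r\downarrow0}\lim_{j\to\infty}\int\psi(y)\,h(\mu_j(x_0+ry))\dd y=T_{x_0}(h)\int\psi\dd y .
\]
Moreover, $\A[\mu_j(x_0+r\,\cdot)]=\sum_{|\alpha|\le k}\partial^\alpha\tilde g_\alpha$, where
\[
 \tilde g_\alpha=\begin{cases}r^{k-|\alpha|}g_{j,\alpha}(x_0+r\,\cdot)&\text{if }|\alpha|<k,\\ g_{j,\alpha}(x_0+r\,\cdot)-g_\alpha(x_0)&\text{if }|\alpha|=k.\end{cases}
\]
These functions tend to zero in $L^1(2Q)$ as first $j\to\infty$ and then $r\downarrow0$. So there is a diagonal sequence $u^n=\mu_{j_n}(x_0+r_n\,\cdot)$, bounded in $L^1(2Q)$, that satisfies (i) and has $\tilde g_\alpha\to0$. The passage from the countable set to all of $\Ebf$ is by density.

By (i), $u^n\ws A_0$. The Leibniz rule gives
\[
 \A v^n=\sum_{|\alpha|\le k}\partial^\alpha\sigma^n_\alpha\quad\text{on }\T^d,
\]
where the $\sigma^n_\alpha$ are smooth, bounded in $L^1$ and tend to zero in distributions, and where $\sigma^n_\alpha\to0$ in $L^1$ for $|\alpha|=k$. As $\A v^n$ has mean zero, we may subtract the mean from each $\sigma^n_\alpha$. For $|\alpha|<k$ we then write $\sigma^n_\alpha=\operatorname{div}\nabla\Delta^{-1}\sigma^n_\alpha$, and repeat until the order is $k$. By Lemma \ref{compact}, the resulting coefficients tend to zero in $L^1$. This proves (ii).
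\end{proof}

\section{Jensen-type inequalities and lower semicontinuity}\label{s6}

\subsection{Jensen-type inequalities}

\begin{theorem}\label{jensen}
Let $\mu_j\ws\mu$ in $\Mbf(\overline\Omega;\R^N)$ satisfy \eqref{constraint} and generate $(\nu_x,\lambda,\nu_x^\infty)$.
\begin{enumerate}
\item[(i)] For $\Leb$-almost every $x\in\Omega$ and all freely $\A$-quasiconvex $h\in\Ebf$,
\[
 h\Bigl(\frac{\mathrm d\mu}{\mathrm d\Leb}(x)\Bigr)\le\dpr{h,\nu_x}+\lambda^a(x)\dpr{h^\infty,\nu_x^\infty}.
\]
\item[(ii)] For $\lambda^s$-almost every $x\in\Omega$ we have $\dpr{\id,\nu_x^\infty}\in\Lambda$, and
\[
 g(\dpr{\id,\nu_x^\infty})\le\dpr{g,\nu_x^\infty}
\]
for all $\Lambda$-convex, positively $1$-homogeneous $g$.
\end{enumerate}
The exceptional sets do not depend on $h$ or $g$.
\end{theorem}

\begin{proof}
(i) Take $x_0$, $u^n$ and $v^n$ from Proposition \ref{local}, with $0\le\zeta\le1$. Since $h$ is Lipschitz, Proposition \ref{core} yields
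\begin{align*}
 h(A_0)&\le\liminf_{n\to\infty}\int_Q\bigl(h(u^n)+C(1-\zeta)|u^n-A_0|\bigr)\dd y\\
 &=T_{x_0}(h)+C\,T_{x_0}(|\cdot-A_0|)\int_Q(1-\zeta)\dd y .
\end{align*}
Let $\zeta\uparrow1$ and use \eqref{bary}.

(ii) In the limit, \eqref{constraint} becomes $\A\mu-\sum_\alpha\partial^\alpha g_\alpha=0$. Apply Theorem \ref{DR} to the measure $(\mu,(g_\alpha\Leb)_\alpha)$, whose singular part is $(\mu^s,0)$. It follows that $\frac{\mathrm d\mu^s}{\mathrm d|\mu^s|}\in\Lambda$ at $|\mu^s|$-almost every point of $\Omega$. By \eqref{bary} and since $0\in\Lambda$, we get $\dpr{\id,\nu_x^\infty}\in\Lambda$ for $\lambda^s$-almost every $x\in\Omega$. Now integrate the linear minorant of Theorem \ref{KK}.
\end{proof}

\subsection{Lower semicontinuity}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a subsequence that realizes the lower limit and generates a Young measure. The function $f^\infty(x,\cdot)$ is $\Lambda$-convex for almost every $x$, hence for every $x\in\overline\Omega$ by continuity. By \eqref{bary} and the hypothesis on $\partial\Omega$, the conclusion of Theorem \ref{jensen}(ii) also holds $\lambda^s$-almost everywhere on $\partial\Omega$. Therefore \eqref{repr}, Theorem \ref{jensen} and \eqref{bary} give
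\[
 \lim_{j\to\infty}\F(\mu_j)\ge\int_\Omega f\Bigl(x,\frac{\mathrm d\mu}{\mathrm d\Leb}\Bigr)\dd x+\int_{\overline\Omega}f^\infty\bigl(x,\dpr{\id,\nu_x^\infty}\bigr)\dd\lambda^s=\F(\mu).
\]
If $f\ge0$ and $\mu_j\ws\mu$ in $\Mbf(\Omega;\R^N)$, regard the $\mu_j$ as measures on $\overline\Omega$. A subsequence converges there to a measure that agrees with $\mu$ in $\Omega$. Discard the nonnegative contribution of $\partial\Omega$ to \eqref{repr} and argue as before.

For necessity, let $f=h\in\Ebf$, $A\in\R^N$, and let $(w_j)$ be a test sequence. After a translation and a dilation, $\overline Q\subset\Omega$. For $\zeta\in C_c^\infty(Q;[0,1])$, the measures $\mu_j=(A+\zeta w_j)\Leb$ converge weakly* to $A\Leb$. Also, $\A\mu_j=\sum_{|\beta|<k}\partial^\beta\sigma_{j,\beta}$ with $\sigma_{j,\beta}\ws0$ supported in $\operatorname{supp}\zeta$. Let $\Phi$ be the fundamental solution of the Laplacian. Then $\sigma_{j,\beta}=\operatorname{div}(\nabla\Phi*\sigma_{j,\beta})$, and $\nabla\Phi*\sigma_{j,\beta}\to0$ in $L^1_{\rm loc}$ because $\nabla\Phi\in L^1_{\rm loc}$. So \eqref{constraint} holds, and lower semicontinuity gives $h(A)\le\liminf_j\int_Qh(A+\zeta w_j)\dd x$. Take $\zeta=1$ on $sQ$ and let $s\uparrow1$. By uniform continuity we obtain \eqref{free}.
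\end{proof}

Together with Proposition \ref{periodic}, this also proves Theorem \ref{block}.

\begin{proof}[Proof of Corollary \ref{bv}]
Put $J_s=\{i:(s,i)\in S\}$. Let $\A$ be the first-order operator of block type on $\mathbb L$ whose blocks are the rows with $J_s\ne\emptyset$, with $\A_s$ the curl in the variables $(x_i)_{i\in J_s}$. Its wave cone contains $e_s\otimes e_i$ for $(s,i)\in S$, and so spans $\mathbb L$. Its periodic solutions of mean zero are the fields $\nabla\psi$ in the statement.

Write $Du_j=\mu_j+a_j\Leb$, where $\mu_j$ takes values in $\mathbb L$ and $a_j\to a$ in $L^1(\Omega;\mathbb L^\perp)$. The partial curls of $\mu_j$ vanish. For $i\notin J_s$ and $l\in J_s$ we have $\partial_i(\mu_j)^s_l=\partial_l(a_j)^s_i$. Thus \eqref{constraint} holds. Along a subsequence realizing the lower limit, let $\mu_j$ generate $(\nu_x,\lambda,\nu_x^\infty)$. Then $Du_j$ generates the same triple with $\nu_x$ translated by $a(x)$. To see this, test with Lipschitz integrands and approximate $a$ in $L^1$ by continuous functions.

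By Proposition \ref{periodic}, Theorem \ref{jensen} applies to the restrictions to $\mathbb L$ of $h=f(x,a(x)+\cdot)$ and $g=f^\infty(x,\cdot)$. We conclude from \eqref{repr} for $Du_j$, discarding the boundary term as above.
\end{proof}

\begin{remark}[Periodic test fields]\label{rem1}
Theorem \ref{block} does not extend to all operators. For $d=N=2$ let
\[
 \A v=(\partial_1v^1-2\partial_2v^2,\ \partial_2v^1-\partial_1v^2).
\]
Then $\det\Ab(\xi)=2\xi_2^2-\xi_1^2$ has no zero in $\mathbb Z^2\setminus\{0\}$. All $Q$-periodic solutions are constant, so every function is $\A$-quasiconvex. But $\Lambda$ contains $(\pm\sqrt2,1)$, and $h=-|\cdot|$ is not lower semicontinuous along plane waves.
\end{remark}

\begin{remark}[The spanning condition]\label{rem2}
Operators of constant rank that violate \eqref{span} are admitted in \cite{ADR}, where the errors tend to zero in $W^{-k,q}$ with $q>1$. Under \eqref{constraint} this is not possible. For $\A=\bar\partial$ in the plane, test sequences converge to zero in $L^1$, so $h=-|\cdot|$ satisfies \eqref{free}. By Ornstein's non-inequality (see \cite{KK}) there are $\phi_j\in C_c^\infty(Q;\mathbb C)$ with $\|\partial\phi_j\|_{L^1}=1$ and $\|\bar\partial\phi_j\|_{L^1}\to0$. Filling $Q$ with small rescaled copies, we may assume $\phi_j\to0$ in $L^1$. Then $\mu_j=\partial\phi_j\ws0$ satisfies \eqref{constraint}, while $\int h(\mu_j)\dd x=-1<0$.
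\end{remark}

\end{document}
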